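\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\N}{\mathrm N}\newcommand{\Res}{\mathrm{Res}}\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\fo}{\mathfrak o}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fn}{\mathfrak n}\newcommand{\fm}{\mathfrak m}\newcommand{\fr}{\mathfrak r}
\newcommand{\fa}{\mathfrak a}\newcommand{\fc}{\mathfrak c}\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}\newcommand{\ff}{\mathfrak f}
\newcommand{\cM}{\mathcal M}\newcommand{\cX}{\mathcal X}\newcommand{\cA}{\mathcal A}
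\newcommand{\cB}{\mathcal B}\newcommand{\cY}{\mathcal Y}
\newcommand{\hf}{\tfrac12}\newcommand{\wt}{\widetilde}

\title{On Subconvexity in the Discriminant of the Base Field: Exponents Independent of the Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a number field of discriminant $D$ having the expected number of small prime ideals; any zero-free half-plane for $\zeta_F$ suffices. We prove subconvex bounds in $D$ for all central values on $\PGL_2$ over $F$, with an explicit saving that does not depend on the degree. For base changes of a fixed modular form, and for cube-free Hecke characters, we obtain the exponents $11/24$ and $11/48$ in $D$ simultaneously with Weyl's exponent in the conductor of the twist. The proof amplifies Motohashi's formula and controls the dual side by a large sieve on average over ideal classes.
\end{abstract}

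\maketitle
\tableofcontents

\section{Introduction}

\subsection{Subconvexity over a Varying Field}

Let $F$ be a number field of degree $d$ and absolute discriminant $D$, and let $\pi$ be a cuspidal representation of $\GL_n(\A_F)$. The full conductor of $L(s,\pi)$ is $D^nC(\pi)$, where $C(\pi)$ is the analytic conductor relative to $F$. The convexity bound is
$$L(\hf,\pi)\ll (D^nC(\pi))^{1/4+\epsilon}.$$
For $n\le 2$ and fixed $F$ it was broken by Michel--Venkatesh \cite{MV}; see \cite{Ya,HY} for recent explicit exponents. The Weyl exponent $1/6$ comes from the cubic moment of Conrey--Iwaniec \cite{CI} and Petrow--Young \cite{PY}. That method was carried to number fields by Nelson \cite{Ne}, Balkanova--Frolenkov--Wu \cite{BFW} and Wu--Xi \cite{WX}. In these works the dependence on $D$ is at best polynomial.

A saving in $D$ is a statement in the level aspect about an $L$-function of degree $nd$ over $\Q$. Already for $n=1$ it is the analytic input for the equidistribution of torus orbits \cite{ELMV}. For $n=2$ and $d=3$ it is a case of the Rankin--Selberg problem solved by Michel \cite{Mi}. For $n=2$ and general fields of larger degree we know of no published saving.

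We work with fields satisfying the following condition.
\begin{itemize}
\item[(P)] For every $x\ge D^{1/200}$, at least $x/(2\log x)$ prime ideals of $F$ have prime norm in $(x,2x]$.
\end{itemize}
The bounds below use (P) only when $D$ is large. Implied constants depend on $d$ and $\epsilon$, and $A$ denotes a constant depending only on $d$.

\begin{theorem}\label{All}
Let $F$ satisfy {\rm (P)}. For every cuspidal representation $\pi$ of $\PGL_2(\A_F)$,
$$L(\hf,\pi)\ll C(\pi)^A\,D^{\frac12-\frac1{336}+\epsilon}.$$
\end{theorem}

\begin{theorem}\label{BC}
Let $f$ be a non-CM holomorphic newform of level $N$ and trivial character. Let $F$ satisfy {\rm (P)}, and suppose that the base change $f_F$ exists as a cuspidal representation. For every Hecke character $\chi$ with $\chi^2=1$ and conductor $\fq$ prime to $2N$,
$$L(\hf,f_F\otimes\chi)\ll_f D^{\frac{11}{24}+\epsilon}\,\N\fq^{\frac13+\epsilon}.$$
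\end{theorem}

For an ideal $\ff$, let $\ff_3$ be the product of the $\fp^n\,\|\,\ff$ with $n\ge3$.

\begin{theorem}\label{Hecke}
Let $F$ satisfy {\rm (P)}, and let $\chi$ be a unitary Hecke character of conductor $\ff$. Then
$$L(\hf,\chi)\ll D^{\frac{11}{48}+\epsilon}\,C(\chi)^{\frac16+\epsilon}\cdot\N\ff_3^{\frac16}\prod_{v\ \mathrm{complex}}C(\chi_v)^A.$$
In particular $L(\hf,\chi)\ll D^{11/48+\epsilon}C(\chi)^{1/6+\epsilon}$ if $F$ is totally real and $\ff$ is cube-free.
\end{theorem}

The last assertion replaces the unspecified power of $D$ in \cite[Theorem 1.1]{BFW} by a subconvex one. Base change exists for all totally real $F$ \cite{Di} and all cubic $F$ \cite{JPSS}. Thus $L(E/F,1)\ll_E D^{11/24+\epsilon}$ for a non-CM elliptic curve $E/\Q$ and such fields satisfying (P). For non-Galois cubic $F$ one has $L(s,f_F)=L(s,f)L(s,f\times\rho)$ with $\rho$ dihedral of conductor $D$. If $L(\hf,f)\ne0$, we save $D^{1/24}$ for $L(\hf,f\times\rho)$, where \cite[Theorem A]{HY} saves $D^{1/64}$.

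\begin{remark}
Suppose $\zeta_F(s)\ne0$ for $\Re s>\sigma$, where $\hf\le\sigma<1$. The explicit formula then gives the prime ideal theorem with error $O(x^{\sigma}\log^2(Dx))$, so {\rm (P)} holds for $D\ge D_0(d,\sigma)$. The three theorems follow with the same exponents, and only the constants depend on $\sigma$. The recent preprint \cite{OA} obtains $\sigma=7/8$ for abelian extensions of $\Q$ and $\Q(\sqrt{-3})$, and \cite{Liu} announces zero-free half-planes over general number fields. We have not verified these works and keep {\rm (P)} as a hypothesis. For almost all fields in many families, see \cite{LTZ}.
\end{remark}

We recall Wu's form of Motohashi's formula. Let $\Psi=\otimes_v\Psi_v$ be a Schwartz function on $\mathrm M_2(\A_F)$. For a vector $W$ in a Kirillov model put $Z(W)=\int W(y)\,d^\times y$. With $W_1,W_2$ running over an orthonormal basis, set
$$h_v(\pi)=\sum_{W_1,W_2}Z(W_1)\overline{Z(W_2)}\int_{\GL_2(F_v)}\Psi_v(g)\langle\pi(g)W_2,W_1\rangle|\det g|_v\,dg,$$
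$$\wt h_v(\psi)=\int\Psi_v\begin{pmatrix}x_1&x_2\\x_3&x_4\end{pmatrix}\psi\Big(\frac{x_1x_4}{x_2x_3}\Big)\prod_i|x_i|_v^{1/2}d^\times x_i .$$
At infinite places let $H_v=h_v$ and $\wt H_v=\wt h_v$. At finite places let
$$H_\fp(\pi)=\frac{L(1,\pi\times\pi)\,h_\fp(\pi)}{\zeta_\fp(2)L(\hf,\pi)^3},\qquad \wt H_\fp(\psi)=\frac{\wt h_\fp(\psi)}{L(\hf,\psi)^2L(\hf,\psi^{-1})^2}.$$
When $\Psi_\fp$ is the indicator function of $\mathrm M_2(\fo_\fp)$, both equal $1$ on unramified arguments and $0$ otherwise. Write $H=\prod_vH_v$, $\wt H=\prod_v\wt H_v$ and $\pi(\chi)=\chi\boxplus\chi^{-1}$.

\begin{theorem}[Wu \cite{Wu}; see {\cite[Theorem 1.2]{BFW}}]\label{Mot}
There are positive constants $c_1,c_2$, both between $D^{-\epsilon}$ and $D^\epsilon$ in order of magnitude, such that
$$\cM:=c_1\sum_{\pi\ \mathrm{cuspidal}}\frac{L(\hf,\pi)^3}{L(1,\pi,\mathrm{Ad})}H(\pi)+c_2\int\frac{|L(\hf,\chi)|^6}{|L(1,\chi^2)|^2}H(\pi(\chi))\,d\chi$$
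satisfies
$$\cM+DS=D^{1/2}\Big(\int|L(\hf,\psi)|^4\wt H(\psi)\,d\psi+DG\Big).$$
Here
$$DG=\sum_\pm\pm\Res_{s=\pm\frac12}\ \zeta_F(\hf+s)^2\zeta_F(\hf-s)^2\wt H(|\cdot|^s),$$
and $DS$ is a constant multiple of
$$\Res_{s=\frac12}\frac{\zeta_F(\hf+s)^3\zeta_F(\hf-s)^3}{\zeta_F(1+2s)\zeta_F(1-2s)}H(\pi(|\cdot|^s)).$$
\end{theorem}

Our measures differ from those of \cite{Wu}. The factor $D^{1/2}$ is verified in \S\ref{Norm}.

\subsection{Main Local Results}

The notation $\lesssim$ hides $\epsilon$-powers of the parameters, and $t(\psi_v)$ is the size of the archimedean parameter of $\psi_v$ (see \S\ref{Not}). We say that $\wt H_v$ has \emph{polar size} $Z$ if each Laurent coefficient of $s\mapsto\wt H_v(|\cdot|^s)$ at $s=\pm\hf$, of fixed index, is $\lesssim Z$. Write $q=\N\fp$.

\begin{proposition}\label{Loc}
There are test functions with the following properties, where $\psi$ is unitary and $j\ge0$ is arbitrary. In all cases but {\rm (5)} we have $H_v\ge0$.
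\begin{enumerate}
\item Let $v$ be real, let $\chi_0$ be unitary, and let $T_v=t(\chi_0)$ be large. Then $H_v(\pi(\chi_0|\cdot|^{i\tau}))\gtrsim1$ for $|\tau|\le1$, and $\wt H_v(\psi)\lesssim(1+t(\psi)/T_v)^{-j}$. The polar size is $T_v$.
\item Let $v\mid\infty$ and $B_v\ge1$. Then $H_v(\pi)\gg1$ if $C(\pi)\le B_v$, and $\wt H_v(\psi)\ll B_v^{O_j(1)}(1+t(\psi))^{-j}$. The polar size is $B_v^{O(1)}$. Here we put $T_v=1$.
\item Let $\chi_0$ be a unitary character of $F_\fp^\times$ with $c(\chi_0)=n\in\{1,2\}$. Then $H_\fp(\pi)\gg1$ if $c(\pi\otimes\chi_0^{-1})\le n$, and $\wt H_\fp(\psi)\ll \mathbf 1_{c(\psi)\le n}$. The polar size is $q^n$.
\item Let $n\ge1$. Then $H_\fp(\pi)\gg1$ if $c(\pi)\le n$, and $\wt H_\fp(\psi)\ll q^n\mathbf 1_{c(\psi)=0}$. The polar size is $q^n$.
\item Let $k\ge0$. Then $H_\fp(\pi)=\lambda_\pi(\fp^k)\mathbf 1_{c(\pi)=0}$, and $\wt H_\fp(\psi)\ll_k q^{-k/2}\mathbf 1_{c(\psi)\le k}$. The polar size is $q^{-k/2}$.
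\end{enumerate}
\end{proposition}

Parts (1) and (3), which supply the Weyl exponent in the conductor, are due to \cite{BFW}.

\subsection{Main Global Steps}\label{Steps}

The results of this subsection hold for all number fields, without (P).

Given $\vec T=(T_v)_{v\mid\infty}$ with $T_v\ge1$, put $T=\prod_v T_v^{[F_v:\R]}$. Let $\cX(\fm,\vec T)$ be the set of unitary Hecke characters of conductor exactly $\fm$ with $t(\psi_v)\le T_v$ for all $v\mid\infty$.

\begin{theorem}\label{Fourth}
For every integral ideal $\fm$ and every $\Lambda\ge1$,
\begin{align}
\int_{\cX(\fm,\vec T)}|L(\hf,\psi)|^2d\psi&\lesssim D^{1/2}\,\N\fm\,T,\label{M2}\\
\sum_{\N\fr\le\Lambda}\int_{\cX(\fm\fr,\vec T)}|L(\hf,\psi)|^4d\psi&\lesssim D\,\N\fm\,T\Lambda\Big(1+\frac{\Lambda^4}D\Big).\label{M4}
\end{align}
\end{theorem}

For $\Lambda\le D^{1/4}$, the right side of \eqref{M4} is the convexity bound for a single fourth power.

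A \emph{datum} consists of coprime ideals $\fq,\fn$, together with a test function of type (3) at each $\fp^n\|\fq$, of type (4) at each $\fp^n\|\fn$, and of type (1) or (2) at each infinite place. Put $B=\N\fn\prod B_v^A$, the product being over the places of type (2).

Fix a prime $\fp_0$ above the least rational prime not dividing $\N(\fq\fn)$, so that $q_0:=\N\fp_0\lesssim1$. At $\fp_0$ we always use the linear combination of functions of type (5) for which
\begin{equation}\label{p0}
H_{\fp_0}(\pi)=\big(\lambda_\pi(\fp_0)-q_0^{1/2}-q_0^{-1/2}\big)^{6d}\,\mathbf 1_{c(\pi)=0}.
\end{equation}
If $\varphi(\pi)$ is a polynomial in the Hecke eigenvalues away from $\fp_0\fq\fn$, let $\cM[\varphi]$ denote $\cM$ with $H$ replaced by $H\varphi$.

\begin{proposition}\label{Amp}
For any datum we have $\cM[1]\lesssim BD^{3/2}\N\fq\,T$. Let $1\le L\le D^{1/8}$ and
$$\cA(\pi)=\sum_{L<\N\fp\le2L,\ \fp\nmid\fp_0\fq\fn}x_\fp\lambda_\pi(\fp),\qquad x_\fp\in[-2,2].$$
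Then $\cM[\cA^2]\lesssim BD^{3/2}\N\fq\,T\cdot L$.
\end{proposition}

\subsection{Discussion on the Method}

The level one family has size $D^{3/2}$, so the bound for $\cM[1]$ recovers exactly convexity in $D$. We therefore amplify, following Duke--Friedlander--Iwaniec \cite{DFI}; Hecke twists of the cubic moment over $\Q$ appear in \cite{Pe}. A twist by $\lambda_\pi(\fl)$ produces a fourth moment to modulus $\fl$, and estimating one modulus at a time loses everything. The gain comes from summing over the moduli of the amplifier, through \eqref{M4}.

The large sieve over number fields \cite{Hu} separates Farey fractions by the norms of their differences. This costs a factor $D^{1/2}$ in the term measuring the size of the family, which we cannot afford. We show instead that clusters of fractions occur in few ideal classes, while bounded coefficients cannot concentrate on few classes. Averaging short vectors over a torus orbit is familiar from \cite{ELMV}.

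We fall short of Weyl's exponent in $D$, and we do not go below it in $C(\chi)$. Even the full range $\Lambda\le D^{1/2}$ in \eqref{M4} would only turn $11/48$ into $5/24$. Also, when $L(s,\chi)$ itself is known to have no zeros in $\Re s>7/8$, one gets $(DC(\chi))^{3/16+\epsilon}$. This is better than Theorem \ref{Hecke} in $D$ and worse in $C(\chi)$.

\section{Preliminaries}

\subsection{Notation and Convention}\label{Not}

We write $\fo$, $\fd$ and $\A$ for the integers, the different and the adeles of $F$. The relation $X\lesssim Y$ means $|X|\ll_{d,\epsilon}Q^\epsilon Y$, where $Q$ is $10D$ times the product of the conductors, norms and lengths in play. By the divisor bound, one bounded constant for each prime factor of a conductor has product $\lesssim1$.

Global $L$-functions have no archimedean factors. Conductor exponents are written $c(\cdot)$. For $v\mid\infty$ let $|\cdot|$ be the usual modulus. Write $\psi_v(z)=(z/|z|)^k|z|^{it}$, with $k\in\{0,1\}$ if $v$ is real, and put $t(\psi_v)=|k|+|t|$.

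The groups $\fo_\fp^\times$ and $\GL_2(\fo_\fp)$ have volume $1$, and archimedean measures are fixed. Let $\rho_F$ be the residue of $\zeta_F$ at $1$. Then
$$\kappa:=\Vol(F^\times\backslash\A^1)\asymp D^{1/2}\rho_F,$$
and $\rho_F^{\pm1}\lesssim1$ by the Brauer--Siegel theorem. We identify $F^\times\backslash\A^\times$ with $F^\times\backslash\A^1\times\R_+$. The measure $d\psi$ is the counting measure times $d\tau/2\pi$, so that
\begin{equation}\label{Pl}
\int\Big|\int_{F^\times\backslash\A^\times}g(y)\psi(y)\,d^\times y\Big|^2d\psi=\kappa\int_{F^\times\backslash\A^\times}|g(y)|^2d^\times y.
\end{equation}

Local representations are unitary, generic and $7/64$-tempered, which suffices by \cite{BB}. For these, \eqref{p0} is nonnegative, and it is $\gg1$ when $c(\pi)=0$. For cuspidal $\pi$ on $\PGL_2$ we use $L(\hf,\pi)\ge0$ \cite{Gu} and $L(1,\pi,\mathrm{Ad})\lesssim1$ \cite{Li}. In particular, every term of $\cM[1]$ and of $\cM[\cA^2]$ is nonnegative.

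\subsection{The Discriminant in Motohashi's Formula}\label{Norm}

In \cite{Wu}, the term of $\pi$ is a sum over pairs from an orthonormal basis of one Godement--Jacquet integral times two Hecke integrals. The term of $\psi$ is a fourfold Tate integral divided by $\Vol(F^\times\backslash\A^1)$. Both sides scale in the same way under a change of Haar measures, so we may use ours.

Then $V:=\Vol(\PGL_2(F)\backslash\PGL_2(\A))\asymp D^{3/2}$. For a cusp form $\phi$ with Kirillov function $W$, Rankin--Selberg unfolding gives
$$\|\phi\|^2=V\kappa^{-1}\Res_{s=0}\int_{\A^\times}|W(y)|^2|y|^sd^\times y.$$
The residue is $\rho_FL(1,\pi,\mathrm{Ad})/\zeta_F(2)$ times the normalized local norms. Hence $L(\hf,\pi)^3H(\pi)/L(1,\pi,\mathrm{Ad})$ occurs with a coefficient $\asymp D^{-1}$.

For the continuous spectrum, our measure is $\asymp D^{1/2}$ times the Iwasawa measure with $\Vol(F\backslash\A)=1$. The Plancherel measure on characters is $\asymp\kappa^{-1}d\chi$. The finite part of the first Whittaker coefficient of the spherical section has modulus $|L(1,\chi^2)|^{-1}$. So the coefficient of the continuous part is $\asymp D^{-1/2}\kappa^{-1}$.

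The fourth moment has coefficient $\kappa^{-1}$. Multiplying by $\kappa D^{1/2}$ gives the normalization of Theorem \ref{Mot}. Finally, changing the additive character translates the Kirillov model, which affects neither $Z(W)$ nor $\|W\|$. The local weights therefore do not depend on the different.

\subsection{Short Vectors in Ideal Lattices}

For $x\in\A^\times$ let $\fc_x=\{\alpha\in F:\alpha x_f\in\widehat\fo\}$. The lattice $\Gamma_x=x_\infty\fc_x\subset F_\infty$ has covolume $\asymp D^{1/2}|x|$. Put
$$n(x)=\#\{\alpha\in F^\times:\ |\alpha x_v|_v\le1\text{ for all }v\}.$$
This counts the nonzero points of $\Gamma_x$ in the unit ball of the sup norm $\|\cdot\|$, and it vanishes if $|x|>1$. Give $C_K=\{x\in F^\times\backslash\A^\times:|x|=1/K\}$ the invariant measure of mass $\kappa$.

\begin{lemma}\label{Short}
For $K>0$ we have
$$\int_{C_K}n(x)\,dx\lesssim K,\qquad\int_{C_K}n(x)^2dx\lesssim K+K^2D^{-1/2}.$$
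If $K\gg D$, then $n(x)\ll KD^{-1/2}$ on all of $C_K$.
\end{lemma}

\begin{proof}
We may assume $K\ge1$. By unfolding, the first integral is $\ll\sum_{\N\fa\le K}(\log2K)^d\lesssim K$.

Let $\lambda_1\le\dots\le\lambda_d$ be the successive minima of $\Gamma_x$, and put $\mu(x)=\lambda_1^d/|x|$. This function is invariant under $\R_+$. The product formula and Minkowski's theorem give $1\le\mu\ll D^{1/2}$. On $C_M$, the condition $\mu\le M$ means $n\ne0$, so the set $\{\mu\le M\}$ has measure $\lesssim M$. Summing dyadically,
\begin{equation}\label{mu}
\int_{C_K}\mu(x)^{-1}dx\lesssim1 .
\end{equation}

Let $\delta$ be a finite idele generating $\fd$, and put $x^*=\delta x^{-1}$. The lattice dual to $\Gamma_x$ is $\Gamma_{x^*}$, and $|x^*|=K/D$. By Minkowski's second theorem and transference \cite[Ch.~VIII]{Ca},
$$\lambda_1\cdots\lambda_d\asymp D^{1/2}/K,\qquad\lambda_d^d\ll D/(K\mu(x^*)).$$
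Suppose $n(x)\ne0$, and let $j\ge1$ be the number of $\lambda_i\le1$. Then
$$n(x)\ll(\lambda_1\cdots\lambda_j)^{-1}\asymp KD^{-1/2}\lambda_{j+1}\cdots\lambda_d.$$
If $K\gg D$, then $\lambda_d\ll1$ and the last assertion follows. In general there are three cases.
\begin{itemize}
\item If $j\le d/2$, then $n(x)^2\ll\lambda_1^{-d}=K/\mu(x)$.
\item If $d/2<j<d$, then $n(x)^2\ll K^2D^{-1}\lambda_d^d\ll K/\mu(x^*)$.
\item If $j=d$, then $n(x)^2\ll K^2/D$.
\end{itemize}
Since $x\mapsto x^*$ preserves measure, \eqref{mu} and $\kappa\lesssim D^{1/2}$ complete the proof.
\end{proof}

\section{Local Analysis}

This section proves Proposition \ref{Loc}.

\subsection{Archimedean Places}

For (1), take the Gaussian weight of \cite[\S3.3.2]{BFW}, centered at the parameter of $\chi_0$ and of width $T_v^\epsilon$. Its explicit form gives the lower bound. The bound for $\wt H_v$ is \cite[Theorem 1.6(1)]{BFW}, and the polar size is \cite[Corollary 5.3]{BFW}.

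For (2), let $\phi\ge0$ be a smooth bump function on $\PGL_2(F_v)$ of integral $1$, with $\phi(g^{-1})=\phi(g)$, supported at scale $r$ around the identity. Put
$$\Psi_v(g)=(\phi*\phi)(g)\,\omega(|\det g|_v),$$
where $\omega\in C_c^\infty(\R_+)$ satisfies $\int\omega(|z|_v^2)|z|_v^2\,d^\times z=1$. Then $H_v(\pi)=\sum_W|Z(\pi(\phi)W)|^2\ge0$.

Fix a unit vector $W_0\in C_c^\infty(F_v^\times)$ with $Z(W_0)\ne0$. Its Sobolev norms in $\pi$ are polynomial in $C(\pi)$, and $Z$ is bounded by a Sobolev norm of fixed order \cite[\S3.2]{MV}. Hence
$$Z(\pi(\phi)W_0)=Z(W_0)+O(rC(\pi)^{O(1)}).$$
Taking $r$ to be a small multiple of a fixed negative power of $B_v$ gives the lower bound.

Each Schwartz seminorm of $\Psi_v$ is now polynomial in $B_v$. Integration by parts in $x_1$ gives the decay of $\wt H_v$. The Laurent coefficients of Tate integrals are tempered distributions, which gives the polar size.

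\subsection{Non-Archimedean Places}

For (3), multiply the test function of \cite[\S4.1]{BFW}, which is adapted from \cite{Ne}, by $q^{2n}$. The three estimates are Lemma 4.1, Corollary 4.7 and (5.1) of \cite{BFW}.

For (4), let $m\asymp q^n$ be the index of $K_0(\fp^n)$ in $\GL_2(\fo_\fp)$, and take $\Psi_\fp=m\mathbf 1_{K_0(\fp^n)}$. Then $h_\fp(\pi)$ is the sum of $|Z(W)|^2$ over an orthonormal basis of the $K_0(\fp^n)$-fixed vectors. If $c(\pi)\le n$, the newvector contributes $\gg1$. The dual weight vanishes for ramified $\psi$. For unramified $\psi$,
$$\wt H_\fp(\psi)=m\,\psi(\varpi)^{-n}q^{-n/2}L(\hf,\psi)^{-2},$$
where $\varpi$ is a uniformizer. This gives the remaining claims.

For (5), let $\Psi_\fp(x)$ be $q^{k/2}$ times the number of lattices $\Gamma\subset\fo_\fp^2$ of index $q^k$ that contain both columns of $x$. Writing $\Gamma=\gamma\fo_\fp^2$, we have
$$\Psi_\fp(x)=q^{k/2}\sum_\gamma\mathbf 1_{\mathrm M_2(\fo_\fp)}(\gamma^{-1}x).$$
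Since $|\det\gamma|=q^{-k}$, the unramified weight is multiplied by the eigenvalue of $q^{-k/2}\sum_\gamma\pi(\gamma)$. That eigenvalue is $\lambda_\pi(\fp^k)$.

Integrating over the two columns separately gives
$$\wt h_\fp(\psi)=q^{k/2}\sum_\Gamma Z_\Gamma(\psi)Z_\Gamma(\psi^{-1}),\qquad Z_\Gamma(\psi)=\int_\Gamma\psi(x/y)|xy|^{1/2}d^\times x\,d^\times y.$$
Let $\Gamma_c=\{(x,y)\in\fo_\fp^2:x\equiv y\bmod\fp^c\}$. Every $\Gamma$ is uniquely of the form $\mathrm{diag}(\varpi^au,\varpi^b)\Gamma_c$, with $a+b+c=k$ and $u\in(\fo/\fp^c)^\times$. Therefore, with $\varphi$ denoting Euler's function,
$$\wt h_\fp(\psi)=\sum_{c=0}^k(k-c+1)\,q^{c-k/2}\varphi(\fp^c)\,Z_{\Gamma_c}(\psi)^2 .$$
On $\Gamma_c$, either $x,y\in\fp^c$, or both have valuation $c-m$ with $1\le m\le c$ and $x/y\in1+\fp^m$. Hence
$$q^cZ_{\Gamma_c}(\psi)=\mathbf 1_{c(\psi)=0}L(\hf,\psi)L(\hf,\psi^{-1})+\zeta_\fp(1)\,\#\{m:\max(1,c(\psi))\le m\le c\}.$$
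This gives the bound for unitary $\psi$. It also shows that $\wt H_\fp(|\cdot|^s)$ is a polynomial of bounded degree in $q^{-1/2\pm s}$ with coefficients $O_k(q^{-k/2})$, which gives the polar size. \qed

\section{Degenerate Terms}

\begin{lemma}\label{Twist}
Fix a datum, and let $\fl$ be a product of at most four primes, none dividing $\fp_0\fq\fn$. For every fixed $j$, with the exponent $A$ in $B$ depending on $j$,
$$\cM[\lambda_\pi(\fl)]\lesssim\frac{B}{\N\fl^{1/2}}\Big(D^{3/2}\N\fq\,T+D^{1/2}\sum_{\fm\mid\fp_0^{6d}\fq\fl}\ \sum_{k\ge0}2^{-jk}\int_{\cX(\fm,2^k\vec T)}|L(\hf,\psi)|^4d\psi\Big).$$
\end{lemma}

\begin{proof}
Apply Theorem \ref{Mot} with functions of type (5) at the primes dividing $\fl$. The weight $\wt H_{\fp_0}$ is $\lesssim\mathbf 1_{c(\psi)\le6d}$ and has polar size $1$. Proposition \ref{Loc} then bounds the fourth moment by the second term above.

The poles in $DG$ have order $O(d)$. By the convexity bound on small circles, the Laurent coefficients of $\zeta_F$ are $\lesssim1$ at $1$ and $\lesssim D^{1/2}$ at $0$. Multiplying the polar sizes gives $DG\lesssim BD\,\N\fq\,T\,\N\fl^{-1/2}$, which accounts for the first term.

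It remains to show $DS=0$. Write $\pi_s=\pi(|\cdot|^s)$. For flat sections, each of the three zeta integrals in $h_v(\pi_s)$ is an entire multiple of $L_v(\hf,\pi_s)$, and this factor has a simple pole at $s=\hf$. So each infinite place contributes a pole of order at most $3$.

For types (3) and (4), $\Psi_\fp$ has compact support in $\GL_2(F_\fp)$. The Godement--Jacquet integral is then entire, so $h_\fp(\pi_s)$ has at most a double pole. The factor $L(1,\pi_s\times\pi_s)/L(\hf,\pi_s)^3$ has a double zero. Thus $H_\fp(\pi_s)$ is regular at $s=\hf$, as it plainly is for type (5).

The global zeta quotient has a pole of order at most $3$. The total order is at most $3d+3\le6d$, and \eqref{p0} vanishes to order $6d$ at $s=\hf$.
\end{proof}

\section{A Large Sieve on Average over Ideal Classes}

Let $Y\ge1$, and let $a(\fa)$ be supported on integral ideals with $Y/2<\N\fa\le Y$, with $|a(\fa)|\le1$. Put
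$$S(\psi)=\sum_\fa a(\fa)\psi(\fa),$$
where $\psi(\fa)=0$ unless $\fa$ is prime to the conductor of $\psi$.

\subsection{Reduction to Additive Characters}

Let $U=\{u\in F_\infty:|u_v-1|\le1/(10T_v)\}$. For $y\in\A^\times$ put
$$\cB(y)=\{\alpha\in\fc_y:\alpha y_\infty\in U\}.$$
Let $E_\fm(y)$ be the set of the $\varphi(\fm)$ additive characters of $\fc_y$ whose annihilator in $\fo$ is exactly $\fm$. Let $\cY\subset F^\times\backslash\A^\times$ be the region $c^{-1}\le Y|y|\le c$, for a large constant $c=c(d)$. It has measure $\asymp\kappa$.

\begin{lemma}\label{Add}
We have
$$\int_{\cX(\fm,\vec T)}|S(\psi)|^2d\psi\ll\kappa T^2\int_\cY\sum_{\eta\in E_\fm(y)}\Big|\sum_{\alpha\in\cB(y)}a(\alpha\fc_y^{-1})\eta(\alpha)\Big|^2d^\times y.$$
\end{lemma}

\begin{proof}
Let $e$ be the standard character of $F\backslash\A$. Let $b$ be a finite adele that generates $(\fd\fm)^{-1}$ at each $\fp\mid\fm$ and is $0$ elsewhere. Put
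$$\Phi(y)=\mathbf 1_U(y_\infty)\,a(\fc_y^{-1})\,e(by_f).$$
For $\psi\in\cX(\fm,\vec T)$ we have $|\int_U\psi|\gg T^{-1}$. The integral over $\widehat\fo^\times$ is a Gauss sum. It has modulus $\N\fm^{1/2}/\varphi(\fm)$ for ideals prime to $\fm$, and it vanishes for the others. So
$$|S(\psi)|^2\ll T^2\varphi(\fm)\Big|\int_{\A^\times}\Phi\psi\Big|^2.$$
Apply \eqref{Pl} to $g(y)=\sum_{\alpha\in F^\times}\Phi(\alpha y)$, which is supported in $\cY$. Then replace $y$ by $yu$ and average over $u\in\widehat\fo^\times$. The character $\alpha\mapsto e(b\alpha y_fu)$ runs uniformly through $E_\fm(y)$, and the lemma follows.
\end{proof}

\subsection{A Single Modulus}

\begin{lemma}\label{One}
We have $\int_{\cX(\fm,\vec T)}|S(\psi)|^2d\psi\lesssim Y(D^{1/2}\N\fm\,T+Y)$.
\end{lemma}

\begin{proof}
Let $z_1$ be the idele with components $T_v$ at infinity and $1$ elsewhere. Let $z_2$ be $z_1$ divided by a finite idele generating $\fm$. Taking differences of points gives
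\begin{equation}\label{Bsize}
|\cB(y)|\le1+n(yz_1).
\end{equation}
Likewise, each class modulo $\fm\fc_y$ meets $\cB(y)$ in at most $1+n(yz_2)$ points. Extend the sum in Lemma \ref{Add} to all characters of $\fc_y/\fm\fc_y$. By orthogonality it is at most $\N\fm\,|\cB(y)|(1+n(yz_2))$.

Put $K_1=Y/T$ and $K_2=K_1/\N\fm$. Unfolding gives $\int_\cY|\cB(y)|\,d^\times y\lesssim K_1$. Also $|\cB(y)|^2\le|\cB(y)|+2n(yz_1)^2$. By Cauchy--Schwarz and Lemma \ref{Short},
$$\int_\cY|\cB(y)|\,n(yz_2)\,d^\times y\lesssim\Big(K_1+\frac{K_1^2}{D^{1/2}}\Big)^{1/2}\Big(K_2+\frac{K_2^2}{D^{1/2}}\Big)^{1/2}\le K_1\Big(1+\frac{K_2}{D^{1/2}}\Big),$$
using $K_2\le K_1$. Multiplying by $\kappa T^2\N\fm$ gives the claim.
\end{proof}

\subsection{Many Moduli}

\begin{proposition}\label{LS}
Let $\Lambda\ge1$ and $X=D\,\N\fm\,T\Lambda+Y$. Then
$$\sum_{\N\fr\le\Lambda}\int_{\cX(\fm\fr,\vec T)}|S(\psi)|^2d\psi\lesssim XY\Big(1+\frac{\Lambda^4}D\Big).$$
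\end{proposition}

\begin{proof}
If $Y\le D\,\N\fm\,T$, summing Lemma \ref{One} over $\fr$ gives $XY(1+\Lambda D^{-1/2})$, which suffices. So assume $Y>D\,\N\fm\,T$. By \eqref{Bsize} and the last part of Lemma \ref{Short},
\begin{equation}\label{Bunif}
|\cB(y)|\ll\frac{Y}{TD^{1/2}}\qquad\text{for every }y\in\cY.
\end{equation}

\emph{Step 1: the sieve in one class.} Put $R=R_0X/Y$, where $R_0=R_0(d)$ is a large constant, and let
$$\Omega=\{\xi\in F_\infty:|\xi_v|\le T_vR^{-1/d}\}.$$
By dilating and translating a fixed function, we find a Schwartz function $w\ge\mathbf 1_U$ whose Fourier transform is supported in $\Omega$ and is $\ll R/T$.

Fix $y\in\cY$. Call $\beta\in F$ a \emph{fraction of modulus $\fr$} if $\N\fr\le\Lambda$ and the character $\alpha\mapsto\exp(2\pi i\,\mathrm{Tr}\,\alpha\beta)$ lies in $E_{\fm\fr}(y)$. Then $\beta\in(\fc_y\fd\fm\fr)^{-1}$. Let $k(y)$ be the largest number of fractions in a translate of $y_\infty\Omega$.

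The sets $E_{\fm\fr}(y)$ are disjoint; call their union $E$. By duality and Schur's test, the large sieve constant for $E$ and $\cB(y)$ is at most
$$\max_{\eta\in E}\sum_{\eta'\in E}\Big|\sum_{\alpha\in\fc_y}w(\alpha y_\infty)\eta(\alpha)\overline{\eta'(\alpha)}\Big|\ll\frac RT\cdot\frac{k(y)}{D^{1/2}|y|}\ll\frac{X\,k(y)}{TD^{1/2}},$$
where we used Poisson summation. By Lemma \ref{Add} and \eqref{Bunif}, the sum in the proposition is therefore
$$\lesssim XY\,D^{-1/2}\int_\cY k(y)\,d^\times y .$$
Since $k\le2+k(k-1)(k-2)$, it remains to prove
\begin{equation}\label{Trip}
\int_\cY k(y)(k(y)-1)(k(y)-2)\,d^\times y\lesssim\Lambda^2+\Lambda^4D^{-1/2}.
\end{equation}

\emph{Step 2: counting triples.} Let $\gamma\ne0$ be the difference of two fractions in one translate of $y_\infty\Omega$. Then
\begin{equation}\label{Diff}
\N(\gamma\fc_y\fd\fm)\le2^d|y|\,TD\,\N\fm/R<1/\Lambda
\end{equation}
if $R_0$ is large enough. If the two fractions had the same modulus $\fr$, then $\gamma\fc_y\fd\fm\fr$ would be a nonzero integral ideal of norm less than $1$. Hence fractions in one translate have distinct moduli.

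Consider three distinct such fractions $\beta_1,\beta_2,\beta_3$, with moduli $\vec\fr=(\fr_1,\fr_2,\fr_3)$. Let $z_{\vec\fr}$ be an idele whose finite part generates $\fd\fm\fr_1\fr_2\fr_3$ and whose infinite components are $R^{1/d}/(2T_v)$. Put $x=y^{-1}z_{\vec\fr}$. The second inequality in \eqref{Diff} gives $|x|^{-1}\le\Lambda^2$.

The elements $\gamma=\beta_1-\beta_2$ and $\gamma'=\beta_1-\beta_3$ are distinct, and both are counted by $n(x)$. Each difference involves only two of the three moduli, so
\begin{equation}\label{Div}
\fr_3\mid\gamma\fc_x^{-1},\qquad\fr_2\mid\gamma'\fc_x^{-1},\qquad\fr_1\mid(\gamma-\gamma')\fc_x^{-1}.
\end{equation}
Let $\nu(x,\vec\fr)$ be the number of pairs $\gamma\ne\gamma'$ that are counted by $n(x)$ and satisfy \eqref{Div}. Within one translate a triple is determined by its moduli. Thus the integrand of \eqref{Trip} is at most $\sum_{\vec\fr}\nu(y^{-1}z_{\vec\fr},\vec\fr)$.

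For each $\vec\fr$ change variables from $y$ to $x$, and then sum over $\vec\fr$ with $x$ fixed. The three ideals on the right in \eqref{Div} are nonzero and integral, of norm at most $2^d\Lambda^2$. The divisor bound gives $\sum_{\vec\fr}\nu(x,\vec\fr)\lesssim n(x)^2$. So the left side of \eqref{Trip} is
$$\lesssim\int_1^{\Lambda^2}\int_{C_K}n(x)^2dx\,\frac{dK}K,$$
and Lemma \ref{Short} proves \eqref{Trip}.
\end{proof}

\section{Fourth Moment Bound}

\begin{proof}[Proof of Theorem \ref{Fourth}]
Let $m\in\{1,2\}$, let $\tau_m$ be the coefficients of $\zeta_F^m$, and suppose $DC(\psi)\ll Z$. Apply the approximate functional equation \cite[\S5.2]{IK} to $L(s,\psi)^m$, with auxiliary function $e^{s^2}$. Truncate, split dyadically, and write the cutoff as a Mellin integral on $\Re s=\epsilon$. This gives
$$|L(\hf,\psi)|^{2m}\lesssim1+R_m(\psi)+\sum_{Y=2^\nu\le Z^{m/2+\epsilon}}\frac1Y\int_\R\Big|\sum_{Y/2<\N\fa\le Y}\tau_m(\fa)\psi(\fa)\Big(\frac Y{\N\fa}\Big)^{\frac12+\epsilon+iu}\Big|^2e^{-|u|}du.$$
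The polar term $R_m(\psi)$ equals $D^{m/2}e^{-|t|}$ if $\psi=|\cdot|^{it}$, and is $0$ otherwise.

The coefficients are $\lesssim1$ and independent of $\psi$. The term $1$ is covered by $Y=1$, and $R_m$ has integral $\ll D^{m/2}$. For $m=1$ and $Z=D\,\N\fm\,T$, Lemma \ref{One} gives \eqref{M2}. For $m=2$ and $Z=D\,\N\fm\,T\Lambda$, Proposition \ref{LS} gives \eqref{M4}.
\end{proof}

\section{Proof of Central Results}

\subsection{The Amplified Cubic Moment}

\begin{proof}[Proof of Proposition \ref{Amp}]
Use Lemma \ref{Twist} with $j=d+2$, so that the sums over $k$ converge. The case $\fl=\fo$, together with \eqref{M4} for $\Lambda=1$, bounds $\cM[1]$.

The Hecke relations give
$$\cA(\pi)^2=\sum_\fp x_\fp^2+\sum_{\fp,\fp'}x_\fp x_{\fp'}\lambda_\pi(\fp\fp').$$
The first sum is $O(L)$, so its contribution is acceptable. In the second, $\N(\fp\fp')\asymp L^2$. The dual conductors are $\fm\fr$, with $\fm\mid\fp_0^{6d}\fq$ and $\fr\mid\fp\fp'$.

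If $\fr$ has $i\in\{0,1,2\}$ prime factors, it divides $\fp\fp'$ for $O(L^{2-i})$ pairs. Apply \eqref{M4} with $\Lambda=(2L)^i\ll D^{1/4}$. The second sum then contributes
$$\lesssim\frac BL\Big(L^2D^{3/2}\N\fq\,T+D^{1/2}\sum_{i=0}^2L^{2-i}\cdot D\,\N\fq\,TL^i\Big)\ll BD^{3/2}\N\fq\,TL.\qedhere$$
\end{proof}

If $D$ is bounded, or if $D\le(\log Q)^{1000}$, then $D\lesssim1$. In that case the arguments below work with $\cA$ replaced by $1$, and (P) is not needed. We therefore assume the contrary. The $O(\log Q)$ primes dividing $\fp_0\fq\fn$ are then negligible among those supplied by (P).

\subsection{Base Change}

\begin{proof}[Proof of Theorem \ref{BC}]
Let $\pi=f_F\otimes\chi$. The ideal $\fq$ is squarefree, and we use type (3) with $\chi_0=\chi_\fp$ at its primes. Let $\fn$ be the conductor of $f_F$, and use type (2) at infinity. Then $B\ll_f1$, $T=1$ and $H(\pi)\gtrsim1$.

Put $L=D^{1/8}$. By the Sato--Tate theorem \cite{BGHT} there is $c=c(d)>0$ with the following property: for large $L$, at most $L/(6d\log L)$ rational primes in $(L,2L]$ have $|\lambda_f(p)|<c$. Each of them lies below at most $d$ prime ideals.

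If $\N\fp=p$ and $\fp\nmid N\fq$, then $|\lambda_\pi(\fp)|=|\lambda_f(p)|$. Taking $x_\fp=\operatorname{sgn}\lambda_\pi(\fp)$, condition (P) therefore gives $\cA(\pi)\gg L/\log L$. By positivity and Proposition \ref{Amp},
$$L(\hf,\pi)^3\lesssim D^{3/2}\N\fq/L=D^{11/8}\N\fq.\qedhere$$
\end{proof}

\subsection{Hecke Characters}

\begin{proof}[Proof of Theorem \ref{Hecke}]
Put
$$G(\chi)=D^{11/48}\big(C(\chi)\N\ff_3\big)^{1/6}\prod_{v\text{ complex}}C(\chi_v)^A.$$
We first show that every interval $I\subset[-1,1]$ of length $\eta$ contains a point $\tau$ with
\begin{equation}\label{Pt}
L(\hf+i\tau,\chi)\lesssim\eta^{-O(1)}G(\chi).
\end{equation}

Take $\fq=\ff\ff_3^{-1}$ and $\fn=\ff_3^2$. Use type (1) at the real places where $t(\chi_v)$ is large. At the other infinite places use type (2) with $B_v\asymp C(\chi_v)^2$. Then $\pi_\tau=\pi(\chi|\cdot|^{i\tau})$ satisfies $H(\pi_\tau)\gtrsim1$ for $|\tau|\le1$.

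Choose $I'\subset I$ of length $\eta/4$, at distance at least $\eta/4$ from the possible pole of $\tau\mapsto L(1+2i\tau,\chi^2)$. On $I'$ this $L$-value is $\lesssim1/\eta$.

Let $L=D^{1/8}$, and let $P\gg L/\log L$ be the number of primes available in $\cA$. We have $\lambda_{\pi_\tau}(\fp)=2\cos(\theta_\fp+\tau\log\N\fp)$ with $\theta_\fp$ real, and the mean square of this over $I'$ is $\gg\eta^2$. So some $\tau_0\in I'$ satisfies $\sum_\fp\lambda_{\pi_{\tau_0}}(\fp)^2\gg\eta^2P$.

Take $x_\fp=\lambda_{\pi_{\tau_0}}(\fp)$. The derivative of $\cA(\pi_\tau)$ in $\tau$ is $O(P\log L)$. Hence $\cA(\pi_\tau)\gg\eta^2P$ on an interval $I''\subset I'$ of length $\gg\eta^2/\log L$. Positivity and Proposition \ref{Amp} give
$$\int_{I''}|L(\hf+i\tau,\chi)|^6d\tau\lesssim\eta^{-6}BD^{3/2}\N\fq\,T/L\ll\eta^{-6}G(\chi)^6,$$
which proves \eqref{Pt}.

To pass to $\tau=0$, let $g(s)=L(s,\chi)(s+2)^{-A_1}$, where $A_1=A_1(d)$ is a large integer. If $L(s,\chi)$ has a pole $s_0$, multiply $g$ by $(s-s_0)/(s-s_0+4)$. Let $M$ be the maximum of $|g|$ on the critical line, attained at $\hf+i\tau_1$. We may assume $M\ge1$.

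On $\Re s=-1$ and $\Re s=2$ we have $g\ll Q^{O(1)}$. The three lines theorem gives $g\ll M$ for $|\Re s-\hf|\le1/\log Q$, and hence $g'\ll M\log Q$ on the critical line. Thus $|g(\hf+i\tau)|\ge M/2$ on an interval of length $\eta\asymp1/\log Q$ around $\tau_1$.

Apply \eqref{Pt} to $\chi|\cdot|^{i\tau_1}$. This twist costs a fixed power of $1+|\tau_1|$, which the choice of $A_1$ absorbs. We obtain $M\lesssim G(\chi)$, and $L(\hf,\chi)\ll M$ completes the proof.
\end{proof}

\subsection{Arbitrary Cusp Forms}

\begin{proof}[Proof of Theorem \ref{All}]
Take $\fq=\fo$, let $\fn$ be the conductor of $\pi$, and use type (2) at infinity. Then $H(\pi)\gtrsim1$ and $B\le C(\pi)^A$.

In Lemma \ref{Twist}, bound two of the four $L$-values by Theorem \ref{Hecke} and the other two by \eqref{M2}. For $\fm\mid\fp_0^{6d}\fl$ this gives
$$\int_{\cX(\fm,2^k\vec T)}|L(\hf,\psi)|^4d\psi\lesssim2^{O_d(k)}\cdot D^{1/2}\N\fl\cdot D^{11/24}(\N\fl\,\N\fl_3)^{1/3}.$$
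The exponent $O_d(k)$ comes from results already proved, so we may now fix $j$ large enough to sum over $k$. We obtain
\begin{equation}\label{Last}
\cM[\lambda(\fl)]\lesssim B\big(D^{3/2}\N\fl^{-1/2}+D^{35/24}\N\fl^{5/6}\N\fl_3^{1/3}\big).
\end{equation}

Put $L=D^{1/112}$. Since $\lambda_\pi(\fp)^2-\lambda_\pi(\fp^2)=1$, condition (P) provides $m\in\{1,2\}$ and $\gg L/\log L$ primes $\fp\nmid\fp_0\fn$, with norm in $(L,2L]$, such that $|\lambda_\pi(\fp^m)|\ge\hf$. Summing over these primes, let
$$\cA(\pi')=\sum_\fp\operatorname{sgn}(\lambda_\pi(\fp^m))\,\lambda_{\pi'}(\fp^m),$$
so that $\cA(\pi)\gtrsim L$.

Expand $\cA^2$ by the Hecke relations. There are $O(L)$ terms with $\fl\in\{\fo,\fp^2,\fp^4\}$. There are $O(L^2)$ terms with $\fl=(\fp\fp')^m$ and $\fp\ne\fp'$, and for these $\fl_3=\fo$ and $L^2\le\N\fl\ll L^4$. By \eqref{Last},
$$\cM[\cA^2]\lesssim B\big(D^{3/2}L+D^{35/24}(L^{17/3}+L^{16/3})\big).$$
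Positivity now gives
$$L(\hf,\pi)^3\lesssim B\big(D^{3/2}L^{-1}+D^{35/24}L^{11/3}\big)\ll BD^{\frac32-\frac1{112}}.\qedhere$$
\end{proof}

\end{document}
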